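\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,tabularx}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Absolutely continuous spectrum beyond the Coulomb threshold]{Absolutely continuous spectrum beyond the Coulomb threshold for discrete Schr\"odinger operators on $\Z^2$}
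\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $H=\Delta+V$, where $\Delta$ is the adjacency operator of $\Z^2$ and $V$ is real. We prove that there is an absolute constant $\delta>0$ such that the bound $|V(n)|\leq C\la n\ra^{-1+\delta}$ alone implies that the absolutely continuous part of $H$ is unitarily equivalent to $\Delta$. No smoothness, oscillation, symmetry or randomness is assumed. Thus the Coulomb rate, which is the exact threshold for embedded eigenvalues on $\Z^2$, is not the threshold for absolutely continuous spectrum. The main point is that, at most energies, a wave cannot be scattered successively through three distinct directions. This follows from a concentration estimate for resonant waves, which rests on the fact that the group velocities at a fixed energy do not lie on a conic. The remaining ingredients are a Hilbert-space-valued forward iteration, an estimate for thin pulses, and Cook's method.
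\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

On $\ell^2(\Z^2)$, let
\[
(\Delta u)(n)=\sum_{|e|=1}u(n+e),\qquad H=\Delta+V,
\]
with $V$ real-valued. In terms of $\widehat u(\xi)=\sum_nu(n)e^{-in\cdot\xi}$, the operator $\Delta$ is multiplication by
\[
h_0(\xi)=2\cos\xi_1+2\cos\xi_2,\qquad \xi\in\T^2=(\R/2\pi\Z)^2.
\]
Its spectrum is $[-4,4]$, and is absolutely continuous of infinite multiplicity. We consider potentials about which nothing is known except their size:
\begin{equation}\label{eq:decay}
|V(n)|\leq C\la n\ra^{-\gamma},\qquad \la n\ra=(1+|n|^2)^{1/2}.
\end{equation}

If $\gamma>1$, short-range scattering theory shows that the absolutely continuous spectrum is unchanged. Ganguly and Liu \cite{GL} recently proved that $\gamma=1$ is the exact threshold for eigenvalues at the regular energies $0<|\lambda|<4$: there are none if $\gamma>1$, and each such energy can be an eigenvalue if $\gamma=1$. This raises the question of what happens to the band itself once the threshold is crossed. We prove that it survives. Table~\ref{tab} shows the resulting picture.

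\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabularx}{\textwidth}{@{}>{\centering\arraybackslash}p{0.23\textwidth}>{\raggedright\arraybackslash}X>{\raggedright\arraybackslash}X@{}}
\toprule
Decay exponent & Eigenvalues with $0<|\lambda|<4$ & Absolutely continuous part\\
\midrule
$\gamma>1$ & None \cite{GL}. & Equivalent to $\Delta$ (classical).\\
$1-10^{-7}\leq\gamma\leq1$ & May occur at any energy \cite{GL}. & Equivalent to $\Delta$ (Theorem~\ref{thm:main}).\\
\bottomrule
\end{tabularx}
\caption{The two sides of the Coulomb threshold on $\Z^2$.}
\label{tab}
\end{table}

In dimension one the corresponding question is well understood. Kiselev \cite{Kis} first went beyond the short-range class and reached $\gamma>3/4$. Christ and Kiselev \cite{CK} and Remling \cite{Rem} reached $\gamma>1/2$, and Deift and Killip \cite{DK} treated all square integrable potentials. Random examples show that the exponent $1/2$ is optimal \cite{KLS}.

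In higher dimensions, Simon \cite{Sim} conjectured that the absolutely continuous spectrum on $\R^d$ is preserved when $\int V^2|x|^{1-d}\,dx<\infty$. This would cover all $\gamma>1/2$. The conjecture and its pointwise form have guided much of the subject; see the surveys \cite{DenSurvey,DenKis}. The positive results require some structure beyond size. Examples are oscillation \cite{Den04,LNS}, control of angular derivatives \cite{Per,Saf}, the regularity needed for Mourre theory \cite{BS}, and randomness, as in Bourgain's theorem on $\Z^2$ \cite{Bou}. Becker and Yang \cite{BY} have now disproved Simon's conjecture, by constructing potentials that satisfy the integral condition and have pure point spectrum. This casts doubt on whether a size condition weaker than short range can suffice when $d\geq2$. To our knowledge, \eqref{eq:decay} was not known to guarantee any absolutely continuous spectrum for any $\gamma<1$, on $\Z^d$ or on $\R^d$, in any dimension $d\geq 2$.

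Our proof uses a feature of the lattice that the Euclidean Laplacian does not have. Write
\[
\Sigma_\lambda=\{h_0=\lambda\},\qquad v=\nabla h_0=-2(\sin\xi_1,\sin\xi_2)
\]
for the Fermi curve and the group velocity. On $\R^2$ the velocities at a fixed energy form a circle. On $\Z^2$, for $0<|\lambda|<4$, the curve $v(\Sigma_\lambda)$ is not a conic. This severely restricts the waves that one potential can scatter at many energies at once.

\section{Main results}

\subsection{Absolutely continuous spectrum}
Throughout, $\delta=10^{-7}$.

\begin{theorem}\label{thm:main}
Suppose that $V:\Z^2\to\R$ satisfies
\[
|V(n)|\leq C\la n\ra^{-1+\delta}
\]
for some $C>0$. Then the absolutely continuous part of $\Delta+V$ is unitarily equivalent to $\Delta$. In particular, $\sigma_{\rm ac}(\Delta+V)=[-4,4]$, with infinite multiplicity at almost every energy.
\end{theorem}

We prove the following local statement, which needs decay only in a half-plane.

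\begin{theorem}\label{thm:local}
Suppose that $V:\Z^2\to\R$ is bounded and that $|V(n)|\leq C\la n\ra^{-1+\delta}$ for $n_1\geq0$. For every $\lambda_0\in(0,4)$ there are an open interval $J\ni\lambda_0$ and an isometry $L^2(J;\ell^2(\mathbb N))\to\ell^2(\Z^2)$ that intertwines multiplication by $\lambda$ with $H$.
\end{theorem}

Theorem~\ref{thm:main} follows. Conjugation by $(-1)^{n_1+n_2}$ turns $\Delta+V$ into $-(\Delta-V)$, so Theorem~\ref{thm:local} also holds for $\lambda_0\in(-4,0)$. Hence the absolutely continuous multiplicity of $H$ is infinite almost everywhere in $[-4,4]$. It is zero elsewhere by Weyl's theorem. This is also the multiplicity function of $\Delta$.

\begin{remark}
We have not tried to optimize $\delta$, and we do not determine the sharp exponent. The spectrum in $(-4,4)$ need not be purely absolutely continuous, by the examples in \cite{GL}.
\end{remark}

\subsection{Concentration estimate}\label{subsec:conc}
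The central estimate concerns a small arc of the Fermi curve. Given $\lambda_0\in(0,4)$, in Section~\ref{sec:geometry} we choose open intervals $J\ni\lambda_0$ and $P$, and an analytic parametrization
\[
\xi(p,\lambda)=(\kappa(p,\lambda),p)\in\Sigma_\lambda,
\]
defined near $\overline P\times\overline J$. The space $L^2(P)$ is taken with respect to $dp/2\pi$. All scales will be powers of one large integer $j$:
\begin{equation}\label{eq:scales}
N=10^6,\qquad R=j^N,\qquad \Lambda=2jR,\qquad \beta_1=j^{-30},\qquad \theta=j^{-4500}.
\end{equation}
The notation $A\lesssim B$ means $A\leq CB$ with $C$ independent of $j$.

\begin{theorem}[Concentration of resonant directions]\label{thm:conc}
Let $W:\Z^2\to\C$ be supported in $\{|n|\leq\Lambda\}$, with
\[
\norm W_2\lesssim1,\qquad \norm W_\infty\lesssim j^{62}\Lambda^{-1}.
\]
Let $T_\lambda$ be the operator on $L^2(P)$ with kernel
\[
K(p,p',\lambda)\,\widehat W\bigl(\xi(p,\lambda)-\xi(p',\lambda)\bigr).
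\]
Here, for $\lambda$ near $\overline J$, the function $K$ is smooth, is supported in a fixed compact subset of $P\times P$, vanishes for $|p-p'|\leq\beta_1$, and satisfies $|\partial^\alpha K|\leq C_\alpha\beta_1^{-|\alpha|}$. Then, for large $j$, there are sets $S_\lambda$, piecewise constant in $\lambda$, each a disjoint union of $O(j^{4260})$ intervals of length $\theta$, such that
\[
\int_J\norm{\one_{P\setminus S_\lambda}T_\lambda}^4\,d\lambda\lesssim j^{-26}.
\]
\end{theorem}

Note that $|S_\lambda|\lesssim j^{-240}$. This is the step that does not carry over to $\R^2$. There, a potential with angular dependence $e^{2i\ell\arg x}$, with $\ell$ comparable to $\Lambda$, couples the waves of angular momenta $-\ell$ and $\ell$ throughout an interval of energies, and these waves occupy all directions. We make no claim about $\R^2$.

\subsection{Overview of the proof}
A potential of size $R^{-1+\delta}$ on a region of diameter $R$ can turn a wave completely, by Bragg reflection. Averaging over the energy does not make a single scattering small. Indeed, a potential of frequency $q$ is resonant with some pair $\xi,\xi+q\in\Sigma_\lambda$ for a whole interval of $\lambda$. But two frequencies $q,q'$ give a resonant triple $\xi-q',\xi,\xi+q$ of distinct points only at exceptional energies. Theorem~\ref{thm:conc} extends this observation from plane waves to arbitrary potentials. So, at most energies, a scattering through an appreciable angle can only return a wave to a direction that it had before.

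To use this, we cut the half-plane into strips and carry a free wave across them one at a time. In the $j$th strip we let the interval of occupied directions grow by $O(j^{-2})$ and discard whatever falls outside. Proposition~\ref{prop:escape} shows that the discarded part is small on average over $\lambda$. Earlier scatterings through very small angles, which Theorem~\ref{thm:conc} does not cover, cause little time delay and are handled by a separate estimate for thin pulses. Cook's method \cite{Cook} then gives Theorem~\ref{thm:local}.

To prove Theorem~\ref{thm:conc}, we expand the fourth Schatten norm of $T_\lambda$ as a sum over quadrilaterals of rays. The energy average keeps only quadrilaterals that close up in space-time. If there are many of them, we find three space-time rays that each nearly meet three others. Unless all six nearly pass through one point, their velocities must nearly lie on a conic.

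Several ideas are borrowed. Treating one lattice coordinate as time in a Hilbert-space-valued recursion follows \cite{GL}. One-way evolution equations averaged over the spectral parameter were proposed for this problem by Denisov \cite{DenEvol,DenSurvey}. The linear algebra in Lemma~\ref{lem:six} is a quantitative form of a classical fact about planar frameworks: $K_{3,3}$ is infinitesimally rigid unless its vertices lie on a conic \cite{BR}.

\section{The velocity curve}\label{sec:geometry}

\subsection{Choice of the arc}
Near a point of $\Sigma_{\lambda_0}$ where $v_1>0$, write $\Sigma_\lambda$ as the graph $\xi(p,\lambda)=(\kappa(p,\lambda),p)$, and set
\[
a=-\partial_p\kappa=\frac{v_2}{v_1},\qquad b=\partial_\lambda\kappa=\frac1{v_1},\qquad s=(a,b).
\]
We write $n=(m,y)$. A ray has slope $dy/dm=a$ and takes time $b$ per unit of $m$. The determinant of two planar vectors is denoted by $\times$.

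\begin{lemma}\label{lem:geometry}
Let $\lambda_0\in(0,4)$. There is $\xi^0\in\Sigma_{\lambda_0}$ with $v_1(\xi^0)>0$ such that the following holds for $\lambda$ near $\lambda_0$, for $p,p',p_1,\dots,p_6$ near $\xi_2^0$, and for all $\zeta\in\Sigma_\lambda$. We have $|\partial_pa|\gtrsim1$ and, with $\xi=\xi(p,\lambda)$ and $\xi'=\xi(p',\lambda)$,
\begin{align}
\bigl|(v(\xi')-v(\xi))\times(v(\zeta)-v(\xi))\bigr|&\gtrsim|p-p'|\,|\zeta-\xi|\,|\zeta-\xi'|,\label{eq:triangle}\\
\Bigl|\det\bigl[(1,a,b,a^2,ab,b^2)(p_\mu,\lambda)\bigr]_{\mu=1}^6\Bigr|&\gtrsim\prod_{\mu<\nu}|p_\mu-p_\nu|.\label{eq:conic}
\end{align}
\end{lemma}

\begin{proof}
For $0<\lambda<4$, the set $\Sigma_\lambda$ is a closed analytic curve in $(-\pi,\pi)^2$. Its curvature is a nonzero multiple of
\[
\cos\xi_1\sin^2\xi_2+\cos\xi_2\sin^2\xi_1=\tfrac\lambda2(1-\cos\xi_1\cos\xi_2)>0.
\]
So the direction of $v$ turns at a nonzero rate. Hence $\partial_pa\neq0$, and $v$ embeds $\Sigma_\lambda$ as an analytic Jordan curve $\Gamma_\lambda$.

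On $\Sigma_{\lambda_0}$, the function $|v|^2=4(2-\cos^2\xi_1-\cos^2\xi_2)$ is not constant, and it attains its maximum at the point $\xi^*$ with $\xi_1^*=\xi_2^*=-\arccos(\lambda_0/4)$. Therefore $\Gamma_{\lambda_0}$ has nonzero curvature at $v(\xi^*)$, and its tangent line there meets it nowhere else. Parametrize $\Sigma_\lambda$ by the polar angle $\phi$. The quotient
\[
\frac{(v(\phi_2)-v(\phi_1))\times(v(\phi_3)-v(\phi_1))}{\prod_{\mu<\nu}\sin\frac12(\phi_\mu-\phi_\nu)}
\]
extends continuously to coinciding angles. By the two properties just noted, it is nonzero for every $\phi_3$ when $\lambda=\lambda_0$ and $\phi_1=\phi_2$ is the angle of $\xi^*$. Compactness gives \eqref{eq:triangle} for $\xi,\xi'$ near $\xi^*$.

Suppose that $1,v_1,v_2,v_1^2,v_1v_2,v_2^2$ were linearly dependent on an arc of $\Sigma_{\lambda_0}$. By analyticity the Jordan curve $\Gamma_{\lambda_0}$ would lie in a conic, and so would be an ellipse. It is invariant under a quarter turn, so $|v|$ would be constant, which is false. Dividing by $v_1^2$, we see that $1,a,b,a^2,ab,b^2$ are linearly independent analytic functions of $p$. Choose $\xi^0$ close to $\xi^*$ so that their Wronskian is nonzero there. The determinant in \eqref{eq:conic}, divided by the Vandermonde determinant, is continuous and is a nonzero multiple of the Wronskian on the diagonal. This proves \eqref{eq:conic}.
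\end{proof}

Let $\bar b=1/v_1(\xi^0)$. Fix intervals $P\ni\xi_2^0$ and $J\ni\lambda_0$ such that the lemma holds near their closures. We take them so small that
\begin{equation}\label{eq:omega}
\omega=\sup_{P\times J}|b-\bar b|
\end{equation}
is less than $\bar b/2$, and less than a constant depending only on $\bar b$ that appears in Section~\ref{subsec:final}. Let $P'$ be the middle third of $P$. Shrinking $J$, we may assume that each level curve of $a(p,\lambda)$ that meets $P'\times J$ is a graph over a fixed neighborhood of $\overline J$, with values in $P$.

We record three facts. First, since $(b,1,a)=v_1^{-1}(1,v_1,v_2)$, \eqref{eq:triangle} gives
\begin{equation}\label{eq:triangle-s}
|(s(p_2)-s(p_1))\times(s(p_3)-s(p_1))|\gtrsim\prod_{\mu<\nu}|p_\mu-p_\nu|.
\end{equation}
Second, $\partial_p\kappa$ is strictly monotone. So the map $(p,p')\mapsto q=\xi(p,\lambda)-\xi(p',\lambda)$ is injective off the diagonal, and
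\begin{equation}\label{eq:chord}
dq\simeq|p-p'|\,dp\,dp'.
\end{equation}
Third, let $\Phi$ be a map of $d$ variables into $\T^d$, bounded in $C^2$ on a fixed neighborhood of a bounded set $X$, with $|\det D\Phi|\geq\eta$ on $X$, where $0<\eta\leq1$. Then $\Phi$ is injective on balls of radius $c\eta$ centered in $X$. Hence, for $F\geq0$,
\begin{equation}\label{eq:change}
\int_XF\circ\Phi\lesssim\eta^{-d-1}\int_{\T^d}F.
\end{equation}

\subsection{Six lines}
Fix $\lambda$. A \emph{line} is a pair $\ell=(p,y)\in P\times\R$, identified with the set $\{(m,y+a(p)m):m\in\R\}$. Two lines with $p\neq p'$ meet at a point $x(\ell,\ell')$. Given lines $\ell_\mu$ and $\ell_\nu'$, let $x_{\mu\nu}=x(\ell_\mu,\ell'_\nu)$, let $m_{\mu\nu}$ be its first coordinate, and write $b_\mu=b(p_\mu)$, $b_\nu'=b(p_\nu')$, and so on. The signed travel time around a quadrilateral is
\begin{multline}\label{eq:R}
\cR(\ell_1,\ell_2;\ell_1',\ell_2')=b_1(m_{11}-m_{12})+b_2(m_{22}-m_{21})\\
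+b_1'(m_{21}-m_{11})+b_2'(m_{12}-m_{22}).
\end{multline}

\begin{lemma}\label{lem:six}
If $\theta$ is small, there are no lines $\ell_1,\ell_2,\ell_3,\ell_1',\ell_2',\ell_3'$ with all of the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|p_\mu-p_\nu'|\geq\theta$ and $|x_{\mu\nu}|\leq3$ for all $\mu,\nu$.
\item $|p_\mu-p_\nu|\geq\theta$ and $|p_\mu'-p_\nu'|+|y_\mu'-y_\nu'|\geq\theta$ for $\mu\neq\nu$.
\item $|\cR(\ell_1,\ell_\mu;\ell_1',\ell_\nu')|\leq\theta^{30}$ for $\mu,\nu\in\{2,3\}$.
\item $|x_{11}-x_{22}|\geq\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (a)--(c). We lift the lines to space-time by assigning the initial times
\[
t_\nu'=(b_1-b_\nu')m_{1\nu},\qquad t_\mu=t_1'+(b_1'-b_\mu)m_{\mu1}.
\]
The time gap $t_\mu-t_\nu'+(b_\mu-b_\nu')m_{\mu\nu}$ equals $\cR(\ell_1,\ell_\mu;\ell_1',\ell_\nu')$, and it vanishes if $\mu=1$ or $\nu=1$. The vectors $z_\mu=(y_\mu,t_\mu)$ and $z_\nu'=(y_\nu',t_\nu')$ are bounded by (a), and $z_\mu-z_\nu'=-m_{\mu\nu}(s_\mu-s_\nu')+O(\theta^{30})$. Thus
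\begin{equation}\label{eq:flex}
(z_\mu-z_\nu')\times(s_\mu-s_\nu')=O(\theta^{30}),\qquad 1\leq\mu,\nu\leq3.
\end{equation}

We first separate the primed directions. Subtracting two of these relations gives
\[
(z_{\nu}'-z_{\tilde\nu}')\times(s_\mu-s_\nu')=O(\theta^{30}+|p_\nu'-p_{\tilde\nu}'|).
\]
Use this for $\mu=1,2$. By \eqref{eq:triangle-s}, we get $|y_\nu'-y_{\tilde\nu}'|\lesssim\theta^{-3}(\theta^{30}+|p_\nu'-p_{\tilde\nu}'|)$. Now (b) forces $|p_\nu'-p_{\tilde\nu}'|\gtrsim\theta^4$ for $\nu\ne\tilde\nu$. So the determinant \eqref{eq:conic} of the six directions is $\gtrsim\theta^{24}$.

Let $L:\R^{12}\to\R^9$ be the linear map of $(z,z')$ given by the left side of \eqref{eq:flex}. For $\pi=(\pi_{\mu\nu})\in\R^9$, the components of $L^*\pi$ are, up to quarter turns,
\[
\sum_\nu\pi_{\mu\nu}(s_\mu-s_\nu')\qquad\text{and}\qquad\sum_\mu\pi_{\mu\nu}(s_\mu-s_\nu').
\]
Put $r=|L^*\pi|$, $A_\mu=\sum_\nu\pi_{\mu\nu}$ and $A_\nu'=\sum_\mu\pi_{\mu\nu}$. For affine functions $f,g$ on $\R^2$, the identity
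\[
(fg)(s)-(fg)(s')=(f(s)-f(s'))g(s)+f(s')(g(s)-g(s'))
\]
shows that
\[
\sum_\mu A_\mu(fg)(s_\mu)-\sum_\nu A_\nu'(fg)(s_\nu')=O(r).
\]
The products $fg$ include all six monomials in \eqref{eq:conic}. Hence $|A_\mu|+|A_\nu'|\lesssim\theta^{-24}r$. For each $\nu$, both $\sum_\mu\pi_{\mu\nu}$ and $\sum_\mu\pi_{\mu\nu}s_\mu$ are then $O(\theta^{-24}r)$. By \eqref{eq:triangle-s},
\[
|\pi|\lesssim\theta^{-27}|L^*\pi|.
\]
So $L$ is onto, its kernel has dimension three, and $(z,z')$ lies within $O(\theta^3)$ of the kernel. The configurations
\[
z_\mu=(y^*,t^*)-m^*s_\mu,\qquad z_\nu'=(y^*,t^*)-m^*s_\nu'
\]
form a three-dimensional subspace of the kernel, and therefore all of it. Thus the six lines pass within $O(\theta^3)$ of one point $(m^*,y^*)$. By (a), every $x_{\mu\nu}$ is within $O(\theta^2)$ of that point, so (d) fails.
\end{proof}

\section{The concentration estimate}

\subsection{Counting quadrilaterals}

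\begin{lemma}\label{lem:count}
Let $t(\ell,\ell')\geq0$ be supported on finitely many pairs of lines, all with $|p-p'|\geq\theta$ and $|x(\ell,\ell')|\leq3$, and let $\sum t^2\leq1$. Let $0<\sigma<1$. Suppose that $\sum t^2\lesssim\sigma$ whenever the sum is restricted to $p$ in an interval of length $\theta$, or to $x(\ell,\ell')$ in a strip of width $\theta$. Then, with $t_{\mu\nu}=t(\ell_\mu,\ell_\nu')$,
\[
\sum_{|\cR(\ell_1,\ell_2;\ell_1',\ell_2')|\leq\theta^{30}}t_{11}t_{12}t_{21}t_{22}\lesssim\sigma^{1/20}.
\]
\end{lemma}

\begin{proof}
Apply Cauchy--Schwarz to $t_{11}t_{22}$ and $t_{12}t_{21}$. It shows that the terms with $|x_{11}-x_{22}|<\theta$ contribute $O(\sigma^{1/2})$.

Let $r(\ell)^2=\sum_{\ell'}t(\ell,\ell')^2$ and $r'(\ell')^2=\sum_\ell t(\ell,\ell')^2$. Put $B=\sigma^{-1/20}$, and let $t^\sharp$ be the restriction of $t$ to the set where $t>Br(\ell)r'(\ell')$. For $f,g\geq0$,
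\[
\sum f(\ell)g(\ell')t^\sharp(\ell,\ell')\leq B^{-1}\sum\frac{f(\ell)t(\ell,\ell')}{r(\ell)}\cdot\frac{g(\ell')t(\ell,\ell')}{r'(\ell')}\leq B^{-1}\norm f_2\norm g_2.
\]
So the matrix $t^\sharp$ has norm at most $B^{-1}$. The terms in which some factor comes from $t^\sharp$ therefore contribute at most $4\operatorname{tr}(t^\sharp t^{T}t\,t^{T})\leq4B^{-1}$.

Regard $r^2$ and $r'^2$ as measures of mass at most one. The remaining terms contribute at most $B^4$ times the product measure of the set $\mathcal G$ of quadruples for which all $t_{\mu\nu}>0$, $|\cR|\leq\theta^{30}$ and $|x_{11}-x_{22}|\geq\theta$. Fix $\ell_1,\ell_1'$, and let $G$ be the corresponding section of $\mathcal G$. By two applications of Cauchy--Schwarz, the fourth power of the measure of $G$ is at most the measure of
\[
\{(\ell_2,\ell_3,\ell_2',\ell_3'):(\ell_\mu,\ell_\nu')\in G\text{ for }\mu,\nu\in\{2,3\}\}.
\]
On this set (a), (c) and (d) of Lemma~\ref{lem:six} hold, so (b) fails. The interval hypothesis shows that two unprimed directions are within $\theta$ only on a set of measure $O(\sigma)$. The strip hypothesis gives the same bound for two primed lines being within $\theta$. Hence $\mathcal G$ has measure $O(\sigma^{1/4})$. The total is $O(\sigma^{1/2}+B^{-1}+B^4\sigma^{1/4})=O(\sigma^{1/20})$.
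\end{proof}

\subsection{Proof of Theorem~\ref{thm:conc}}
Set
\[
\sigma=j^{-4200},\qquad \rho=\theta^{31}.
\]
Then $\rho^2\Lambda\geq1$. Cover $J$ by disjoint intervals of length $\rho$. Fix one, with center $\lambda'$, and let $\varpi\geq0$ be a smooth bump function at scale $\rho$ that is at least $1$ on it. It suffices to find one set $S$ of the stated form with
\begin{equation}\label{eq:window}
\rho^{-1}\int\varpi(\lambda)\norm{\one_{P\setminus S}T_\lambda}^4\,d\lambda\lesssim j^{-26}.
\end{equation}

\medskip\noindent\emph{Step 1: decomposition.}
Take a smooth partition of unity $\psi_r(p)=\psi((p-r)/\rho)$, $r\in\rho\Z$, with $\psi$ supported in $(-1,1)$. Cut the plane into squares $Q$ with side $\rho\Lambda$ and center $\Lambda x_Q$, and let $W_Q=W\one_Q$. Only squares with $|x_Q|\leq2$ matter. For $\alpha=(r,Q,r')$, let $T_\alpha$ be the operator $\psi_rT_\lambda\psi_{r'}$ with $W$ replaced by $W_Q$. We keep only indices with $r,r'\in P$ and $|r-r'|\geq\beta_1/2$, since the others give zero. By \eqref{eq:chord}, for all $\lambda\in\operatorname{supp}\varpi$,
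\[
\norm{T_\alpha}_{\HS}^2\lesssim t_\alpha^2:=\beta_1^{-1}\int_{|q-\xi(r,\lambda')+\xi(r',\lambda')|\leq C\rho}|\widehat W_Q(q)|^2\,dq.
\]
A point $q$ in one of these discs determines $r-r'$ up to $O(\rho)$, and then $r$ up to $O(\rho/\beta_1)$. So the discs overlap $O(\beta_1^{-1})$ times, and
\begin{equation}\label{eq:talpha}
\sum_{r,r'}t_\alpha^2\lesssim j^{60}\norm{W_Q}_2^2.
\end{equation}

Partition $\R$ into intervals of length $\theta$. Call one \emph{heavy} if the sum of $t_\alpha^2$, over those $\alpha$ whose $r$ lies in it, exceeds $\sigma$. By \eqref{eq:talpha} there are $O(j^{4260})$ heavy intervals. Let $S$ be the union of these intervals and their neighbors. Call $\alpha$ \emph{light} if its $r$ is not in a heavy interval, and put $X=\sum_{\alpha\text{ light}}T_\alpha$. Then $\one_{P\setminus S}T_\lambda=\one_{P\setminus S}X$, so $\norm{\one_{P\setminus S}T_\lambda}^4\leq\operatorname{tr}(X^*X)^2$.

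\medskip\noindent\emph{Step 2: nonstationary phase.}
The quantity $\rho^{-1}\int\varpi\operatorname{tr}(X^*X)^2\,d\lambda$ is a sum, over four light indices $\alpha_{\mu\nu}$, of the integrals
\[
\rho^{-1}\int\varpi\,\overline{T_{\alpha_{11}}(p_1,p_1')}\,T_{\alpha_{12}}(p_1,p_2')\,\overline{T_{\alpha_{22}}(p_2,p_2')}\,T_{\alpha_{21}}(p_2,p_1')
\]
in the five variables $p_1,p_2,p_1',p_2',\lambda$. Each integral is $O(\prod t_{\alpha_{\mu\nu}})$. Let $\bar x_{\mu\nu}$ be the point $x_Q$ belonging to $\alpha_{\mu\nu}$. The integrand is $e^{i\Lambda\Phi}$ times an amplitude, where
\begin{multline*}
\Phi=(\bar x_{11}-\bar x_{12})\cdot\xi(p_1,\lambda)+(\bar x_{22}-\bar x_{21})\cdot\xi(p_2,\lambda)\\
+(\bar x_{21}-\bar x_{11})\cdot\xi(p_1',\lambda)+(\bar x_{12}-\bar x_{22})\cdot\xi(p_2',\lambda).
\end{multline*}
The amplitude is supported in a set of diameter $O(\rho)$. Since $\rho^{-1}\leq\rho\Lambda$, its derivatives of order $k$ are $O_k(j^C(\rho\Lambda)^k)$, with $C$ independent of $k$.

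Suppose that some first derivative of $\Phi$ has modulus at least $j\rho$ somewhere on the support. Then it has modulus at least $j\rho/2$ on the whole support, and each integration by parts gains a factor $j^{-1}$. The number of terms is polynomial in $j$, so these terms contribute less than any power of $j^{-1}$.

We are left with the terms for which all five derivatives are at most $j\rho$. The condition on $\partial_{p_1}\Phi$ says that $\bar x_{11}$ and $\bar x_{12}$ lie within $j\rho$ of a common line of slope $a(p_1)$. The conditions for $p_2,p_1',p_2'$ are analogous. Finally, $\partial_\lambda\Phi$ is the expression \eqref{eq:R} formed from the points $\bar x_{\mu\nu}$.

\medskip\noindent\emph{Step 3: reduction to Lemma~\ref{lem:count}.}
Use the lines $(p,y)\in(P\cap\rho\Z)\times j\rho\Z$ at energy $\lambda'$. Let $\tilde t(\ell,\ell')$ be the sum of $t_\alpha$ over light $\alpha=(r,Q,r')$ such that
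\[
|r-p|\leq2\rho,\qquad|r'-p'|\leq2\rho,\qquad \operatorname{dist}(x_Q,\ell)+\operatorname{dist}(x_Q,\ell')\leq Cj\rho.
\]
For such $\alpha$ we have $|x_Q-x(\ell,\ell')|\lesssim j\rho/\beta_1=o(\theta^{30})$. If $C$ is large enough, each product $\prod t_{\alpha_{\mu\nu}}$ left from Step~2 occurs in the expansion of $\prod\tilde t(\ell_\mu,\ell_\nu')$ for some four lines, and these lines satisfy $|\cR|\leq\theta^{30}$.

Each $\alpha$ contributes to $O(1)$ entries of $\tilde t$, and each entry has $O(j^2/\beta_1)=O(j^{32})$ summands. By \eqref{eq:talpha},
\[
\sum\tilde t^{\,2}\leq M:=C'j^{92}.
\]
Put $t=M^{-1/2}\tilde t$. The interval hypothesis of Lemma~\ref{lem:count} holds because the indices are light. The sum of $|W|^2$ over a strip of width $O(\theta\Lambda)$ is $O(\theta j^{124})=O(\sigma)$, so \eqref{eq:talpha} gives the strip hypothesis. The remaining terms therefore contribute $O(M^2\sigma^{1/20})=O(j^{184-210})$. This proves \eqref{eq:window}. \qed

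\section{The forward iteration}

From now on $V$ is as in Theorem~\ref{thm:local}. We take the Fourier transform in $y$, so that a function on $\Z^2$ becomes a sequence $u(m)\in L^2(\T,dp/2\pi)$. For a function of $\lambda$, the norm includes the $L^2$ norm in $\lambda\in J$ unless $\lambda$ is displayed.

\subsection{Construction}
Let $m_j=j^N$, so that $m_j^\delta=j^{1/10}$ and $m_{j+1}-m_j\simeq m_j/j$. Let $V_j$ be the restriction of $V$ to
\[
\{m_j\leq m<m_{j+1},\ |y|\leq jm_j\}.
\]
Then
\begin{equation}\label{eq:Vj}
\norm{V_j}_2\lesssim1,\qquad
\sum_m\norm{V_j(m,\cdot)}_\infty\lesssim j^{-9/10},\qquad
\sum_m\norm{V_j(m,\cdot)}_\infty^2\lesssim j^{-4/5}m_j^{-1}.
\end{equation}
Multiplication by $V_j(m,\cdot)$ becomes a convolution $V_{j,m}$ in $p$. Put $w=b^{1/2}$. The free wave with amplitude $c\in L^2(P)$ is
\[
(\cE c)(m)=we^{i\kappa m}c.
\]
On $L^2(P)$ define the self-adjoint operator
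\begin{equation}\label{eq:Tj}
T_j=T_j(\lambda)=\sum_mwe^{-i\kappa m}V_{j,m}e^{i\kappa m}w.
\end{equation}
Its kernel is $w(p)w(p')\widehat V_j(\xi(p,\lambda)-\xi(p',\lambda))$, and $\norm{T_j}\lesssim j^{-9/10}$ uniformly in $\lambda$.

Let $\varepsilon_j=j^{-2}$, and let $I$ be the middle third of $P'$. Starting from a large index $j_*$, set
\[
I_{j_*}=I,\qquad I_{j+1}=I_j+[-4\varepsilon_j,4\varepsilon_j].
\]
Choose $j_*$ so large that all $I_j$ lie in a compact subset of the interior of $P'$, and that $\prod_{j\geq j_*}(1+\norm{T_j}^2)\leq2$ for all $\lambda$. Let $\chi_j(p)\in[0,1]$ be a smooth cutoff at scale $\varepsilon_j$ that equals $1$ within distance $2\varepsilon_j$ of $I_j$ and vanishes beyond distance $3\varepsilon_j$. Given a nonzero $c_*\in C_c^\infty(J\times I)$, define
\begin{equation}\label{eq:iteration}
c_{j_*}=c_*,\qquad c_{j+1}=(1-i\chi_jT_j\chi_j)c_j.
\end{equation}
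Then $c_j$ is smooth and is supported in $J\times I_j$, so $\chi_jc_j=c_j$. Implied constants may depend on $c_*$ unless we say otherwise.

\begin{lemma}\label{lem:apriori}
We have $\norm{c_*(\lambda)}\leq\norm{c_j(\lambda)}\leq2\norm{c_*(\lambda)}$ for every $\lambda$. Moreover,
\begin{align}
\norm{\partial_\lambda c_j}+\norm{\partial_pc_j}&\lesssim jm_j,\label{eq:crude}\\
\norm{\partial_\lambda(e^{i(\kappa-\bar b\lambda)m_j}c_j)}&\leq(2\omega+o(1))m_j\norm{c_*}\qquad(j\to\infty).\label{eq:arrival}
\end{align}
\end{lemma}

\begin{proof}
The first claim follows from $\norm{(1-iA)c}^2=\norm c^2+\norm{Ac}^2$ for self-adjoint $A$. By \eqref{eq:Tj}, the commutators of $\chi_lT_l\chi_l$ with $\partial_\lambda$ and $\partial_p$ have norm $O(m_l)$. The product rule gives \eqref{eq:crude}.

The functions $e^{i(\kappa-\bar b\lambda)m_l}c_l$ are propagated by the factors
\[
e^{i(\kappa-\bar b\lambda)(m_{l+1}-m_l)}\bigl(1-ie^{i\kappa m_l}\chi_lT_l\chi_le^{-i\kappa m_l}\bigr).
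\]
Only the differences $m-m_l$ occur in these phases. So the $\lambda$-derivative of this factor has norm at most $(\omega+O(l^{-9/10}))(m_{l+1}-m_l)$. The product rule gives \eqref{eq:arrival}.
\end{proof}

The next proposition says that very little is lost by the cutoffs in \eqref{eq:iteration}. Let
\[
F_j(\lambda)=\{\zeta\in\Sigma_\lambda:\operatorname{dist}(\zeta,\xi(I_j,\lambda))\geq\varepsilon_j\},
\]
equipped with arc length.

\begin{proposition}\label{prop:escape}
Let $W:\Z^2\to\C$ satisfy $|W|\leq|V_j|$. Define $D=D(\lambda):L^2(P)\to L^2(F_j(\lambda))$ by $Dc=\widehat{W\cE c}\,|_{F_j(\lambda)}$. Then, for large $j$ and uniformly in $W$,
\[
\int_J\norm{D(\lambda)c_j(\lambda)}^2\,d\lambda\lesssim j^{-10}.
\]
\end{proposition}

For the rest of this section we fix a large $j$ and use the notation \eqref{eq:scales}, so that $R=m_j$. Let $k=\lceil j^{1-60/N}\rceil$. Then $j_*\leq k<j$ and $m_k\simeq j^{-60}R$. Choose $\beta_0\simeq j^{30}/R$ such that $\beta_1/\beta_0$ is a power of two. Let $\varphi$ be smooth, real and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $k\leq l<j$, split
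\[
T_l=T_l^0+\sum_\beta T_l^\beta+T_l^+,\qquad \beta=2\beta_0,4\beta_0,\dots,\beta_1,
\]
by multiplying the kernel by, respectively,
\[
\varphi\Bigl(\frac{p-p'}{\beta_0}\Bigr),\qquad
\varphi\Bigl(\frac{p-p'}{\beta}\Bigr)-\varphi\Bigl(\frac{2(p-p')}{\beta}\Bigr),\qquad
1-\varphi\Bigl(\frac{p-p'}{\beta_1}\Bigr).
\]
The operator $T_l^0$ has the form \eqref{eq:Tj}, with $V_l(m,\cdot)$ replaced by its convolution with a real kernel of bounded $\ell^1$ norm. So it is self-adjoint and has norm $O(l^{-9/10})$. Hence
\[
U_l=(1-iT_{j-1}^0)\cdots(1-iT_l^0),\qquad U_j=1,
\]
are uniformly bounded. They enlarge supports by at most $2j\beta_0\leq\theta$. Since $\chi_l=1$ on the supports of $T_l^0c_l$ and $T_l^\beta c_l$, iterating \eqref{eq:iteration} gives
\begin{equation}\label{eq:duhamel}
c_j=U_kc_k-i\sum_{l=k}^{j-1}U_{l+1}\Bigl(\sum_\beta T_l^\beta\chi_l+\chi_lT_l^+\chi_l\Bigr)c_l.
\end{equation}
The operators $U_{l+1}T_l^\beta\chi_l$ and $U_{l+1}\chi_l$ map into functions supported in $I_{l+1}\subset I_j$.

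\subsection{Thin pulses}
Let $p_0(\lambda)$ be a level curve of the slope $a$ that meets $P'\times J$. Write
\[
\xi_0(\lambda)=\xi(p_0(\lambda),\lambda),\qquad \nabla=\partial_\lambda+p_0'(\lambda)\partial_p,\qquad \tilde\kappa=\kappa(p,\lambda)-\kappa(p_0(\lambda),\lambda).
\]
Both $\nabla\tilde\kappa$ and $\partial_p\nabla\tilde\kappa=-\nabla a$ vanish on the curve. Therefore
\begin{equation}\label{eq:quadratic}
\nabla\tilde\kappa=O(|p-p_0(\lambda)|^2).
\end{equation}

\begin{lemma}\label{lem:pulse}
Let $0<\beta\leq\beta_1$ and $k\leq l\leq j$. Let $c(\lambda,p)$ be smooth and supported where $|p-p_0(\lambda)|\lesssim\beta$. Assume that $U_lc$ is supported in $J\times I_j$. Then
\[
\norm{DU_lc}^2\lesssim j^{12}R^{-1}\bigl(j(1+R\beta^2)\norm c^2+\norm c\,\norm{\nabla c}\bigr).
\]
\end{lemma}

\begin{proof}
As the factors of $U_l$ are applied to $c$, the support stays within $O(\beta+j\beta_0)$ of the curve, and $R(j\beta_0)^2\leq1$. In the formula \eqref{eq:Tj} for these factors we may replace $\kappa$ by $\tilde\kappa$. Also, $\nabla$ commutes with the convolutions, which do not depend on $\lambda$. By \eqref{eq:quadratic}, the function $\tilde c=U_lc$ satisfies
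\begin{equation}\label{eq:ctilde}
\norm{\tilde c}\lesssim\norm c,\qquad \norm{\nabla\tilde c}\lesssim\norm{\nabla c}+j(1+R\beta^2)\norm c.
\end{equation}

Write $W\cE\tilde c=e^{in\cdot\xi_0(\lambda)}G_\lambda$, so that
\[
G_\lambda(m,y)=W(m,y)\int e^{iyr}\,(e^{im\tilde\kappa}w\tilde c)\big|_{p=p_0(\lambda)+r}\,\frac{dr}{2\pi}.
\]
Plancherel's theorem in $y$, together with \eqref{eq:Vj} and \eqref{eq:quadratic}, gives
\begin{equation}\label{eq:G}
\norm G\lesssim R^{-1/2}\norm{\tilde c},\qquad
\norm{\partial_\lambda G}\lesssim R^{-1/2}\bigl(\norm{\nabla\tilde c}+(1+R\beta^2)\norm{\tilde c}\bigr).
\end{equation}
Let $G^*(q)=\sup_{\lambda\in J}|\widehat G_\lambda(q)|^2$. The one-dimensional Sobolev inequality gives
\[
\int_{\T^2}G^*\lesssim\norm G^2+\norm G\norm{\partial_\lambda G}.
\]

If $\tilde c(\lambda)\neq0$ and $\zeta\in F_j(\lambda)$, then $|\zeta-\xi_0(\lambda)|\geq\varepsilon_j/2$. Let $\Phi(\zeta)=\zeta-\xi_0(h_0(\zeta))$. By the coarea formula,
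\[
\norm{D\tilde c}^2\lesssim\int_{h_0(\zeta)\in J,\ |\Phi(\zeta)|\geq\varepsilon_j/2}G^*(\Phi(\zeta))\,d\zeta.
\]
The Jacobian of $\Phi$ is $1-v(\zeta)\cdot\xi_0'$. We have $v(\xi_0)\cdot\xi_0'=1$. Since the direction of $v$ is constant along $\xi_0$, the vector $D^2h_0(\xi_0)\xi_0'$ is parallel to $v(\xi_0)$. Hence $\xi_0'\cdot\partial_p[v(\xi(p,\lambda))]=0$ at $p=p_0$. Thus $\{x:x\cdot\xi_0'=1\}$ is the tangent line of $\Gamma_\lambda$ at $v(\xi_0)$. Letting $p'\to p$ in \eqref{eq:triangle}, we obtain
\[
|1-v(\zeta)\cdot\xi_0'|\gtrsim|\zeta-\xi_0|^2\gtrsim j^{-4}.
\]
By \eqref{eq:change}, $\norm{D\tilde c}^2\lesssim j^{12}\int G^*$. Now use \eqref{eq:ctilde} and \eqref{eq:G}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:escape}}
We apply $D$ to the three kinds of terms in \eqref{eq:duhamel}.

\medskip\noindent\emph{Step 1: the initial wave.}
Use a smooth partition of unity in the variable $a(p,\lambda)$ to split $c_k$ into $O(\beta_1^{-1})$ pieces with bounded overlap, each supported within $O(\beta_1)$ of a level curve. Apply Lemma~\ref{lem:pulse} to each piece. By Cauchy--Schwarz and \eqref{eq:crude},
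\begin{equation}\label{eq:term1}
\norm{DU_kc_k}^2\lesssim\beta_1^{-1}j^{12}R^{-1}(jR\beta_1^2+jm_k)\lesssim j^{-17}.
\end{equation}

\medskip\noindent\emph{Step 2: small angles.}
We bound the Hilbert--Schmidt norm of $DU_{l+1}T_l^\beta\chi_l$ one column at a time. Let $p_\alpha(\lambda)$ be the level curve $a=\alpha$. Let $c^\alpha(\lambda,p)$ be the kernel of $T_l^\beta\chi_l$ at $(p,p_\alpha(\lambda))$. It is supported where $|p-p_\alpha(\lambda)|\simeq\beta$. By \eqref{eq:chord} and \eqref{eq:Vj},
\[
\int\norm{c^\alpha}^2\,d\alpha\lesssim\beta^{-1}.
\]
The derivative $\nabla$ associated with $p_\alpha$ annihilates $p-p_\alpha(\lambda)$. On the factors $w$ and $\chi_l$ it costs $O(j^2)$. On $\widehat V_l(\tilde\kappa,p-p_\alpha)$ it gives $O(\beta^2)\partial_1\widehat V_l$, by \eqref{eq:quadratic}, and $\norm{\partial_1\widehat V_l}_2\lesssim R$. Hence
\[
\int\norm{\nabla c^\alpha}^2\,d\alpha\lesssim(j^2+R\beta^2)^2\beta^{-1}.
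\]
Lemma~\ref{lem:pulse} now yields
\begin{equation}\label{eq:term2}
\int_J\norm{DU_{l+1}T_l^\beta\chi_l}_{\HS}^2\,d\lambda\lesssim j^{14}\Bigl(\frac1{R\beta}+\beta\Bigr)\lesssim j^{-16}.
\end{equation}

\medskip\noindent\emph{Step 3: three distinct directions.}
We have $\norm{V_l}_\infty\lesssim m_k^{-1+\delta}\lesssim j^{62}\Lambda^{-1}$. So Theorem~\ref{thm:conc} applies to $T=\chi_lT_l^+\chi_l$ and gives sets $S_\lambda$.

If $f$ is supported in $\{|n|\leq\Lambda\}$, the trace inequality gives $\norm{\widehat f}_{L^2(\Sigma_\lambda)}^2\lesssim\Lambda\norm f_2^2$. With \eqref{eq:Vj}, this shows that $\norm{D(\lambda)}^2\lesssim j$. Therefore
\begin{equation}\label{eq:term3}
\int_J\norm{DU_{l+1}\one_{P\setminus S_\lambda}T}^2\,d\lambda\lesssim j\cdot j^{-13}=j^{-12}.
\end{equation}

For each of the intervals $A$ that make up $S_\lambda$, let $A^*$ be the concentric interval of triple length. By the support properties of $U_{l+1}$,
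\[
\norm{DU_{l+1}\one_{S_\lambda}T}^2\lesssim j^{4260}\sum_A\norm{D\one_{A^*\cap I_j}}_{\HS}^2\norm{\one_AT}_{\HS}^2.
\]
Suppress $\lambda=h_0(\zeta)$ from the notation. The integral over $J$ of the last sum is at most a constant times
\begin{equation}\label{eq:triple}
\int_{|r|\leq2\theta}\int_X\bigl|\widehat W(\zeta-\xi(p))\bigr|^2\,\bigl|\widehat V_l(\xi(p+r)-\xi(p'))\bigr|^2\,d\zeta\,dp\,dp'\,dr,
\end{equation}
where $X\subset\T^2\times\R^2$ is defined by
\[
\lambda\in J,\qquad \zeta\in F_j(\lambda),\qquad p,p'\in I_j,\qquad|p-p'|\geq\beta_1/2.
\]
For fixed $r$, consider the map $(\zeta,p,p')\mapsto(\zeta-\xi(p),\ \xi(p+r)-\xi(p'))$. Using $d\lambda=v(\zeta)\cdot d\zeta$ and $d\xi=(b\,d\lambda-a\,dp,\ dp)$, we find that its Jacobian at $r=0$ has modulus
\[
b(p)b(p')\,\bigl|(v(\xi(p'))-v(\xi(p)))\times(v(\zeta)-v(\xi(p)))\bigr|.
\]
Both $p$ and $p'$ lie in $I_j$, so $\zeta$ is at distance at least $\varepsilon_j$ from both $\xi(p)$ and $\xi(p')$. By \eqref{eq:triangle}, the Jacobian is $\gtrsim\beta_1\varepsilon_j^2=j^{-34}$ on $X$. The same holds for $|r|\leq2\theta$. By \eqref{eq:change} and \eqref{eq:Vj}, the integral \eqref{eq:triple} is $O(\theta j^{170})$. Thus
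\begin{equation}\label{eq:term4}
\int_J\norm{DU_{l+1}\one_{S_\lambda}T}^2\,d\lambda\lesssim j^{4260-4500+170}=j^{-70}.
\end{equation}

In \eqref{eq:duhamel} there are at most $j$ values of $l$ and $O(\log j)$ values of $\beta$, and $\sup_\lambda\norm{c_l(\lambda)}\lesssim1$. So \eqref{eq:term1}, \eqref{eq:term2}, \eqref{eq:term3} and \eqref{eq:term4} give $\norm{Dc_j}\lesssim j^{-5}$. \qed

\section{Absolutely continuous spectrum}

\subsection{Approximate eigenfunctions}
Let $f_j=V_j\cE c_j$. Put $c(m_{j_*})=c_*$ and
\[
c(m+1)-c(m)=-i\chi_jwe^{-i\kappa m}f_j(m),\qquad m_j\leq m<m_{j+1}.
\]
By \eqref{eq:iteration}, $c(m_j)=c_j$. By \eqref{eq:Vj}, $\norm{c(m)-c_j}\lesssim j^{-9/10}$ in the $j$th strip. Define
\[
u(m)=we^{i\kappa m}c(m)\quad(m\geq m_{j_*}),\qquad u(m)=0\quad(m<m_{j_*}).
\]
Write $d(m)=c(m+1)-c(m)$. Since $\lambda-2\cos p=2\cos\kappa$,
\[
((\Delta-\lambda)u)(m)=we^{i\kappa m}\bigl(e^{i\kappa}d(m)-e^{-i\kappa}d(m-1)\bigr).
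\]
Consequently,
\begin{equation}\label{eq:errors}
(H-\lambda)u=e_*+\sum_{j\geq j_*}e_j,\qquad e_j=e_j'+e_j''.
\end{equation}
Here $e_*$ is supported in $m\in\{m_{j_*}-1,m_{j_*}\}$. The term $e_j''$ is the restriction of $Vu-f_j$ to the $j$th strip. The term $e_j'$ is supported in $m_j\leq m\leq m_{j+1}$, and
\[
\widehat{e_j'}(\xi)=M_j(\xi)\widehat f_j(\xi),\qquad M_j(\xi)=1-i\chi_jw^2(e^{i\kappa}-e^{-i\xi_1}),
\]
with $\chi_j,w,\kappa$ evaluated at $p=\xi_2$. Because $w^{-2}=-2\sin\kappa$,
\begin{equation}\label{eq:M}
|M_j(\xi)|\lesssim|\xi_1-\kappa(\xi_2,\lambda)|\qquad\text{where }\chi_j(\xi_2)=1.
\end{equation}

We measure the errors in the time domain. Let $f$ be a smooth $\ell^2(\Z^2)$-valued function of $\lambda$ with compact support in $J$. Set
\[
\check f(t)=\frac1{\sqrt{2\pi}}\int e^{-it\lambda}f(\lambda)\,d\lambda,\qquad
\cJ_tf=\int_{-\infty}^te^{it'H}\check f(t')\,dt',\qquad
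\cN(f)=\sup_t\norm{\cJ_tf}.
\]
Cauchy--Schwarz and Plancherel's theorem give
\begin{equation}\label{eq:L1}
\cN(f)\leq\norm{\check f}_{L^1(dt)}\lesssim\norm f^{1/2}\norm{\partial_\lambda f}^{1/2}.
\end{equation}
Differentiating $e^{itH}\check f(t)$ gives
\begin{equation}\label{eq:cook}
\cJ_t((H-\lambda)f)=-ie^{itH}\check f(t),\qquad \cJ_\infty((H-\lambda)f)=0.
\end{equation}
Fix a smooth function $\vartheta$ with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\vartheta_L(m)=\vartheta(m/L)$.

\begin{lemma}\label{lem:errors}
Uniformly in $L\geq1$, we have $\cN(e_j)+\cN(\vartheta_Le_j)\lesssim j^{-13/10}$.
\end{lemma}

\begin{proof}
We may assume that $j$ is large. Let $R=m_j$. By Lemma~\ref{lem:apriori}, in the $j$th strip $(\cE c_j)(m)$ has norm $O(1)$, and its $\lambda$-derivative has norm $O(R)$. In that strip,
\[
e_j''=V(u-\cE c_j)+(V-V_j)\cE c_j,\qquad |V|\lesssim j^{1/10}R^{-1},\qquad|V-V_j|\lesssim j^{-4/5}R^{-1}.
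\]
The strip has width $O(R/j)$, so
\begin{equation}\label{eq:sizes}
\begin{aligned}
\norm{e_j''}+R^{-1}\norm{\partial_\lambda e_j''}&\lesssim R^{-1/2}j^{-13/10},\\
\norm{f_j}+\norm{e_j'}+R^{-1}\norm{\partial_\lambda e_j'}&\lesssim R^{-1/2}j^{-2/5}.
\end{aligned}
\end{equation}
Also $|\vartheta_L(m)-\vartheta_L(m_j)|\lesssim j^{-1}$ on the support of $e_j$. In view of \eqref{eq:L1}, it remains to prove that $\cN(e_j')\lesssim j^{-3/2}$.

Let $\tau=j/R$ and $g=(\Delta-\lambda-i\tau)^{-1}e_j'$. We claim that
\begin{equation}\label{eq:lorentz}
\norm{\tau g}^2\simeq\int_J\int_{\T^2}\frac{\tau^2\,|M_j\widehat f_j|^2}{(h_0(\xi)-\lambda)^2+\tau^2}\,d\xi\,d\lambda\lesssim R^{-1}j^{-6}.
\end{equation}
Put $\tau'=j^3\tau$. The region $|h_0-\lambda|\geq\tau'$ contributes $O(R^{-1}j^{-6})$, by \eqref{eq:sizes}. In the rest, the points within $3\varepsilon_j/2$ of $\xi(I_j,\lambda)$ contribute $O(R^{-1}\tau'^2)$, by \eqref{eq:M}. Each remaining point is within $C\tau'$ of every point of an arc of $F_j(\lambda)$ of length $\tau'$. So these points contribute at most a constant times
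\[
\frac1{\tau'}\int_{|\eta|\leq C\tau'}\int_J\int_{F_j(\lambda)}|\widehat f_j(\zeta+\eta)|^2\,d\zeta\,d\lambda\,d\eta.
\]
Proposition~\ref{prop:escape}, with $W=e^{-in\cdot\eta}V_j$, bounds this by $C\tau'j^{-10}=CR^{-1}j^{-6}$. This proves \eqref{eq:lorentz}.

Now write
\[
e_j'=(H-\lambda)g-(V+i\tau)g.
\]
The function $\check g$ solves $\partial_t\check g=-i\Delta\check g-\tau\check g+i\check e_j'$. The energy inequality and \eqref{eq:cook} give
\[
\cN((H-\lambda)g)^2=\sup_t\norm{\check g(t)}^2\leq2\norm g\norm{e_j'}\lesssim j^{-4}.
\]
For the second term, note that $|V|\lesssim\tau$ where $m\geq R/2$. For the region $m<R/2$ we use the Combes--Thomas argument. If $c$ is small, conjugation by $e^{c\tau|m-R|}$ changes $\Delta$ by at most $\tau/2$ in norm, and this weight is bounded on the support of $e_j'$. Hence the parts of $g$ and of
\[
\partial_\lambda g=(\Delta-\lambda-i\tau)^{-1}(\partial_\lambda e_j'+g)
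\]
in $m<R/2$ are exponentially small in $j$. Therefore $\norm{(V+i\tau)g}\lesssim R^{-1/2}j^{-3}$ and $\norm{(V+i\tau)\partial_\lambda g}\lesssim R^{1/2}$. By \eqref{eq:L1}, $\cN((V+i\tau)g)\lesssim j^{-3/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}\label{subsec:final}
By Lemma~\ref{lem:errors}, the series
\[
\Psi(t)=\cJ_te_*+\sum_j\cJ_te_j
\]
converges uniformly in $t$. Define $\Omega c_*=\Psi(\infty)=\lim_{t\to\infty}\Psi(t)$. The map $\Omega$ is linear. The construction of the errors commutes with multiplication by $\lambda$, so \eqref{eq:cook} gives
\begin{equation}\label{eq:intertwine}
\Omega(\lambda c_*)=H\Omega c_*.
\end{equation}
We show that $\Omega$ is bounded above and below. In the rest of the proof, $c,C>0$ depend only on $\bar b$ and $\vartheta$.

Recall that $\bar b/2\leq w^2\leq2\bar b$. By Lemma~\ref{lem:apriori} and Plancherel's theorem, for all sufficiently large $m$ (depending on $c_*$),
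\begin{equation}\label{eq:flux}
c\norm{c_*}\leq\norm{\check u(\cdot,m)}\leq C\norm{c_*},\qquad
\norm{(t-\bar bm)\check u(t,m)}\leq C\omega m\norm{c_*}.
\end{equation}
Here the norms are in $L^2(dt;\ell^2(\Z))$. For the second bound we used \eqref{eq:arrival}; passing from $m_j$ to $m$ within a strip adds only $O(m_j/j)$.

Let $g_L=[\Delta,\vartheta_L]u$. Then $(H-\lambda)\vartheta_Lu=\vartheta_L(H-\lambda)u+g_L$. By \eqref{eq:errors}, \eqref{eq:cook} and Lemma~\ref{lem:errors},
\begin{equation}\label{eq:balance}
-ie^{itH}\vartheta_L\check u(t)=\Psi(t)+\cJ_tg_L+o(1)\qquad(L\to\infty),
\end{equation}
uniformly in $t$. Moreover,
\begin{equation}\label{eq:gL}
\norm{\check g_L(t)}^2\leq CL^{-2}\sum_{L-1\leq m\leq2L+1}\norm{\check u(t,m)}^2.
\end{equation}

\medskip\noindent\emph{Upper bound.}
By \eqref{eq:flux} and \eqref{eq:gL}, for large $L$ we have $\norm{(L+|t|)\check g_L}_{L^2(dt)}\leq CL^{1/2}\norm{c_*}$. Hence $\norm{\check g_L}_{L^1(dt)}\leq C\norm{c_*}$. Let $t\to\infty$ and then $L\to\infty$ in \eqref{eq:balance}. We get
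\[
\norm{\Omega c_*}\leq C\norm{c_*}.
\]

\medskip\noindent\emph{Lower bound.}
Fix $t$ and take $L$ large. For $t'\leq t$ and $m\geq L-1$, we have $\bar bm-t'\geq\bar bL/2-t'>0$. The second bound in \eqref{eq:flux}, together with \eqref{eq:gL} and Cauchy--Schwarz, gives
\[
\int_{-\infty}^t\norm{\check g_L(t')}\,dt'\leq C\omega\norm{c_*}.
\]
Letting $L\to\infty$ in \eqref{eq:balance}, we obtain
\begin{equation}\label{eq:lower}
\norm{\check u(t)}_{\ell^2(\Z^2)}\leq\norm{\Psi(t)}+C\omega\norm{c_*}.
\end{equation}
On the other hand, if $\omega$ is small, then \eqref{eq:flux} and Chebyshev's inequality give
\[
\int_{\bar bL/2}^{3\bar bL}\sum_{L\leq m\leq2L}\norm{\check u(t,m)}^2\,dt\geq cL\norm{c_*}^2
\]
for large $L$. So $\limsup_{t\to\infty}\norm{\check u(t)}\geq c\norm{c_*}$, and \eqref{eq:lower} yields
\[
\norm{\Omega c_*}\geq(c-C\omega)\norm{c_*}.
\]
We take the constant mentioned after \eqref{eq:omega} so small that $C\omega\leq c/2$.

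Thus $\Omega$ extends to an operator $L^2(J\times I)\to\ell^2(\Z^2)$ that is bounded above and below and satisfies \eqref{eq:intertwine}. Taking adjoints shows that $\Omega^*\Omega$ commutes with multiplication by $\lambda$. Hence $\Omega(\Omega^*\Omega)^{-1/2}$ is an isometry that intertwines multiplication by $\lambda$ with $H$. Since $L^2(I)$ is infinite-dimensional, this proves Theorem~\ref{thm:local}, and with it Theorem~\ref{thm:main}. \qed

\end{document}
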